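\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cod}{\operatorname{cod}}
\newcommand{\jz}{\langle z\rangle}

\title{\Large\sf A generating function for ODE type blowup\\ in the Fujita type heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the solutions of $u_t=\Delta u+|u|^{p-1}u$ near an arbitrary ODE type blowup solution, however degenerate. For all $n\ge1$ and $p>1$, their blowup is reduced to the minimization of a $C^k$ function of $n$ variables. This function determines the blowup time, the blowup set and the profiles, and its jets at distinct blowup points can be varied independently through the initial data. As a result we obtain the codimension of every blowup pattern with definite leading terms, and a corresponding restriction on the patterns in generic families with any number of parameters. For Sobolev subcritical $p$ the reduction applies to every blowup solution vanishing at infinity.
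\end{abstract}

\tableofcontents

\section{Introduction}
Let $n\ge1$ and $p>1$. Consider
\begin{equation}\label{eq}
u_t=\Delta u+|u|^{p-1}u\quad\text{in }\R^n\times(0,T(u_0)),\qquad u|_{t=0}=u_0\in X,
\end{equation}
where $X=C_0(\R^n)$ carries the sup norm and $T(u_0)$ is the maximal existence time. No sign or symmetry is assumed. If $T=T(u_0)<\infty$, we denote the set of blowup points by $\Sigma(u_0)$ and put
\[
w_a(z,\tau)=(T-t)^{\frac1{p-1}}u(a+z\sqrt{T-t},t),\qquad T-t=e^{-\tau}.
\]
Spatially constant blowup corresponds to $w_a=\pm\kappa$, where $\kappa=(p-1)^{-\frac1{p-1}}$. We say that the blowup is of \emph{ODE type}, and write $u_0\in\cO$, if
\begin{enumerate}[({a}1)]
\item $\sup_{t<T}(T-t)^{\frac1{p-1}}\|u(t)\|_\infty<\infty$,
\item $|w_a|\to\kappa$ locally uniformly as $\tau\to\infty$, for every $a\in\Sigma(u_0)$.
\end{enumerate}
If $(n-2)p<n+2$, every finite time blowup satisfies (a1) and (a2), by Giga-Kohn \cite{GK85,GK87,GK89} and Giga-Matsui-Sasayama \cite{GMS}.

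At an ODE type blowup point $a$ one of the following holds, locally uniformly in $z$ (see \cite{FK,FL,V}; it also follows from Theorem \ref{thm2} below).
\begin{enumerate}[({case} i)]
\item There is a subspace $W(a)\subset\R^n$ of dimension $L(a)\ge1$ such that
\[
|w_a|=\kappa-\tfrac{\kappa}{4p\tau}(|z_W|^2-2L)+o(\tau^{-1}),
\]
where $z_W$ is the orthogonal projection of $z$ onto $W$. In this case we put $m(a)=4$.
\item $|w_a|-\kappa$ decays exponentially. We put $W(a)=\{0\}$ and $L(a)=0$, and let $m(a)\in\{4,6,\dots,\infty\}$ be the supremum of the even $m$ such that $|w_a|-\kappa=O(e^{(1-m/2)\tau})$.
\end{enumerate}
The point is called nondegenerate if $L(a)=n$.

For $n=1$ and nonnegative data, Herrero-Vel\'azquez \cite{HV} showed that blowup at a single nondegenerate point is stable and generic. According to \cite{MZ22}, they also treated genericity for $n\ge2$ in an unpublished text. Stability for $n\ge2$ is due to Merle-Zaag \cite{MZ97} and Fermanian Kammerer-Merle-Zaag \cite{FMZ} for subcritical $p$, and to Harada \cite{H} for all $p>1$. Much less is known near a degenerate solution. Examples of (case ii) were constructed by Bricmont-Kupiainen \cite{BK} and Merle-Zaag \cite{MZ22}, and Khenissy-R\'eba\"i-Zaag \cite{KRZ} proved that the order of the profile is upper semicontinuous.

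This paper describes all solutions near any ODE type blowup solution, and uses this description to measure how unstable each blowup pattern is. Let $r=n-L(a)$, and let $\cod(a)$ be the number of monomials in $r$ variables of degrees $2,\dots,m(a)-1$. That is,
\[
\cod(a)=\frac{r(r+1)(r+5)}6\ \text{ in (case i)},\qquad
\cod(a)=\binom{n+m(a)-1}{n}-n-1\ \text{ in (case ii)},
\]
and $\cod(a)=\infty$ if $m(a)=\infty$.

\begin{thm}\label{thm1}
Let $n\ge1$, $p>1$, $d\ge0$ and $\Upsilon\in C^1(\R^d;X)$. For all $v$ in a residual subset of $X$, every member $u_0=\Upsilon(y)+v$ of the perturbed family which belongs to $\cO$ satisfies
\begin{equation}\label{count}
\sum_{a\in\Sigma(u_0)}\bigl(1+\cod(a)\bigr)\le d+1 .
\end{equation}
If $(n-2)p<n+2$, this holds for every member which blows up.
\end{thm}

Thus a generic $d$-parameter family has at most $d+1$ simultaneous ODE type blowup points. One flat direction requires $2$ parameters, two require $7$, and three require $16$. Infinite blowup sets have infinite codimension in $\cO$. Theorem \ref{thm1} follows from the main result, Theorem \ref{thm2}, which is stated in the next section. Theorem \ref{thm3} shows that the count in \eqref{count} is exact.

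\section{Notations and Main result}
Put $A_z=\Delta_z-\frac z2\cdot\nabla_z$ and $\rho=(4\pi)^{-n/2}e^{-|z|^2/4}$. For $j=0,1$, let $\Pi_j$ be the orthogonal projection of $L^2_\rho(\R^n)$ onto the polynomials of degree at most $j$. Thus $\Pi_0g=\int g\rho\,dz$. If $Q$ is a homogeneous polynomial, $e^{-\Delta}Q$ is the eigenfunction of $A_z$ with leading part $Q$. The letter $\nu$ denotes a multi-index.

\begin{thm}\label{thm2}
Let $n\ge1$, $p>1$, $k\ge5$ and $\varphi_0\in\cO$. Let $a_1,\dots,a_N$ be distinct points of $\Sigma(\varphi_0)$. There exist a neighborhood $\cU\subset\cO$ of $\varphi_0$ in $X$, an open interval $I$, a bounded open set $\Omega\subset\R^n$ and a function
\[
G=G(u_0,S,x)\in C^1\bigl(\cU\times I;C^k(\overline\Omega)\bigr),\qquad \pa_SG<0,
\]
with the following properties.
\begin{enumerate}[\rm(i)]
\item For every $u_0\in\cU$ we have $T(u_0)\in I$ and $\Sigma(u_0)\subset\Omega$. The function $G_{u_0}=G(u_0,T(u_0),\cdot)$ satisfies
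\[
\min_{\overline\Omega}G_{u_0}=0,\qquad \Sigma(u_0)=\{x\in\overline\Omega;\ G_{u_0}(x)=0\}.
\]
\item Let $u_0\in\cU$ and $a\in\Sigma(u_0)$. If $\nabla^2G_{u_0}(a)\ne0$, then {\rm(case i)} holds and $W(a)$ is the range of $\nabla^2G_{u_0}(a)$. Otherwise {\rm(case ii)} holds. If $G_{u_0}(a+x)=Q(x)+o(|x|^m)$ with $Q$ homogeneous of degree $m\in[3,k]$, possibly zero, then for some $c>0$
\[
e^{(\frac m2-1)\tau}(|w_a|-\kappa)\to-c\,e^{-\Delta}Q\qquad\text{locally uniformly}.
\]
\item The map $u_0\mapsto\bigl(\pa_x^\nu G(u_0,T(\varphi_0),a_i)\bigr)_{|\nu|\le k,\,1\le i\le N}$ has surjective derivative at $\varphi_0$.
\end{enumerate}
\end{thm}

The set $\Sigma(\varphi_0)$ may be infinite, and the solution may blow up with both signs. We call $a\in\Sigma(\varphi_0)$ \emph{definite} for $G$ if $m(a)<k$ and, for some $c>0$ and all small $x$,
\[
G_{\varphi_0}(a+x)\ge c\,(|x_{W(a)}|^2+|x|^{m(a)}).
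\]
By (ii), nondegenerate points are definite. In (case ii) with $m(a)<k$, the condition says that the leading form of the profile is positive definite. This is automatic when $n=1$.

\begin{thm}\label{thm3}
In Theorem {\rm\ref{thm2}}, assume that $\Sigma(\varphi_0)=\{a_1,\dots,a_N\}$ and that each $a_i$ is definite. Consider the data near $\varphi_0$ which have, near each $a_i$, a blowup point with the same $L$ and $m$ as $a_i$. They form a $C^1$ submanifold of $X$ of codimension exactly $N-1+\sum_i\cod(a_i)$.
\end{thm}

\begin{rem}
The case $N=1$, $\cod(a_1)=0$ of Theorem \ref{thm3} is the stability of nondegenerate blowup \cite{FMZ,H}, here for data vanishing at infinity. For $p\ge\frac{n+2}{n-2}$ we make no claim about blowup that is not of ODE type. For supercritical $p$, the persistence of ODE type behavior under a change of the blowup point was proved by Wang-Wei-Wu \cite{WWW} through a Liouville theorem. For mean curvature flow, results analogous to the case $d=0$ of Theorem \ref{thm1} are found in \cite{SX,Sz,DHS}.
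\end{rem}

\begin{rem}
We work with $P=|u|^{1-p}/(p-1)$, which solves
\begin{equation}\label{eqP}
P_t=\Delta P-1-q\frac{|\nabla P|^2}{P},\qquad q=\frac p{p-1}.
\end{equation}
Blowup is the first vanishing of $P$. But $P$ cannot serve as $G$: it is undefined after $T(u_0)$, and at a nondegenerate point its final profile is of order $|x|^2/|\log|x||$.

Instead, for each $(x,S)$ we find the affine correction of $P$ at an earlier time that removes the $n+1$ unstable modes centered at $(x,S)$. This is a Lyapunov-Perron construction in a scale of Banach spaces, as in \cite{VG}. Translation invariance makes the family of corrections Legendrian, and $G$ is its generating function (Lemma \ref{contact}; see \cite{AGV} for these notions). The concavity of the last term in \eqref{eqP} then shows that blowup points are \emph{minima} of $G$ (Lemma \ref{sign}). Theorems \ref{thm1} and \ref{thm3} follow by Thom's transversality argument.
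\end{rem}

\section{Preliminary}
\subsection{Functional inequalities}
Put $\jz=(1+|z|^2)^{1/2}$, $|g|_m=\sup\jz^{-m}|g|$ and $\|g\|_m=|g|_m+|\nabla g|_m$. For $j=0,1$ put $A_j=A_z+\frac{j+1}2$.

\begin{lem}\label{semi}
For $m\ge2$, $j=0,1$ and $\tau>0$,
\begin{align*}
\|e^{\tau A_j}(1-\Pi_j)g\|_m&\le C_m\min\{(1+\tau^{-1/2})|g|_m,\ \|g\|_m\},\\
\|e^{-\tau A_j}\Pi_jg\|_m&\le C_me^{-\tau/2}|g|_m .
\end{align*}
\end{lem}
\begin{proof}
The second bound is clear. We have $e^{\tau A_z}g(z)=g_\tau(e^{-\tau/2}z)$ with $g_\tau=e^{(1-e^{-\tau})\Delta}g$, which gives the first bound for $\tau\le1$. Let $\tau\ge1$ and $|g|_m=1$. The remainder $r$ in the Taylor expansion of $g_\tau$ of degree $j$ at $0$ satisfies
\[
|r(y)|\le C(|y|^{j+1}+|y|^m),\qquad|\nabla r(y)|\le C(|y|^j+|y|^m).
\]
Hence $R(z)=r(e^{-\tau/2}z)$ satisfies $\|R\|_m\le Ce^{-(j+1)\tau/2}$. Finally $e^{\tau A_z}(1-\Pi_j)g=(1-\Pi_j)R$.
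\end{proof}

\subsection{Local comparison}
In this subsection $s=-t\in(0,1]$.

\begin{lem}\label{bar}
Let $\ell\ge1$, and let $\eta>0$ satisfy $(6\eta)^p<\eta$. There is $K_0$ such that for $K\ge K_0$ the following holds for functions on $\overline{B_{3K}}\times[-1,0)$.
\begin{enumerate}[\rm(i)]
\item Let $0\le\mathsf V\le\ell/s$, $v\ge1$ and $v_t=\Delta v+\mathsf Vv$. Assume that $J_t\le\Delta J+\mathsf VJ$ where $J>0$, that $J\le Ks^{-\ell}$, and that $J(\cdot,-1)\le0$. Then $J\le\eta v$ in $B_K\times[-1,0)$.
\item Let $u$ solve the equation in \eqref{eq}, with $|u|^{p-1}\le\ell/(2s)$, $|u|\le Ks^{-\ell}$ and $|u(\cdot,-1)|<\eta$. Then $|u|\le3\eta$ in $B_K\times[-1,0)$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $j=2\ell+2$, $\zeta=(|x|-K-Ks^{1/4})_+$ and $\Psi=s^{-\ell}\zeta^j$. Then $\Psi=0$ on $B_K$ and $\Psi\ge Ks^{-\ell}$ on $\pa B_{3K}$. If $K^2\ge8n$,
\[
\Psi_t-\Delta\Psi-\tfrac\ell s\Psi\ge js^{-\ell}\zeta^{2\ell}\bigl(\tfrac K8s^{-3/4}\zeta-j\bigr).
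\]
The right side is negative only where $\zeta<8js^{3/4}/K$. So it is at least $-j^2(8j/K)^{2\ell}$, which exceeds $-\eta$ for large $K$.

For (i), compare $J$ with the supersolution $\eta(1+t)v+\Psi$. For (ii), put $\bar u=\eta(3+2t)+\Psi$, so that $\bar u_t-\Delta\bar u\ge\eta+\ell\Psi/s$. At a first point where $|u|=\bar u$, either $|u|\le6\eta$ or $|u|\le2\Psi$. In both cases $|u|^p<\eta+\ell\Psi/s$, which is impossible.
\end{proof}

We record a consequence. Suppose that $|v_t-\Delta v|\le C_0(|v|+\Theta)$ in $D\times[-s_0,0)$, where $D$ is open and $\Theta>0$ is a constant. For $D'\Subset D$,
\begin{equation}\label{local}
|v|\le\Theta s^{-\ell}\ \text{ in }D\times[-s_0,0)\quad\Longrightarrow\quad|v|\le C\Theta\ \text{ in }D'\times[-s_0,0),
\end{equation}
with $C$ independent of $v$ and $\Theta$. To see this, fix a small $s_1$, rescale $[-s_1,0)$ to $[-1,0)$, and apply (i) with potential $0$ to $e^{-C_0(t+s_1)}s_1^{\ell}(|v|+\Theta)/(2\Theta)-1$.

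\subsection{Uniform ODE behavior}
The next proposition is proved in Appendix \ref{appC}. For subcritical $p$, estimates of this kind go back to \cite{MZ98,FMZ}.

\begin{pro}\label{unif}
Let $\varphi_0\in\cO$. Then $\Sigma(\varphi_0)$ is compact and nonempty. For any $\eta\in(0,1)$ and any open $\Omega_0\supset\Sigma(\varphi_0)$, there exist $M>0$ and a neighborhood $\cU\subset\cO$ of $\varphi_0$ in $X$ with the following property. If $u_0\in\cU$, then $|T(u_0)-T(\varphi_0)|<\eta$, and at every point where $|u(x,t)|\ge M$ we have $x\in\Omega_0$ and
\begin{equation}\label{ode}
P_t\le-\tfrac12,\qquad|\nabla P|^2\le\eta P,\qquad|\pa_t^j\pa_x^\nu P|\le C_{j,\nu}P^{1-j-|\nu|/2}.
\end{equation}
The constants $C_{j,\nu}$ depend only on $n,p,j,\nu$.
\end{pro}

In particular $|u(x,\cdot)|$ increases once it reaches $M$, and from then on $P\ge\frac12(T(u_0)-t)$. Since $\sqrt P$ is uniformly Lipschitz where it is small, $P(a,t)\to0$ at every blowup point $a$. Hence $P(a,t)\le C(T(u_0)-t)$ once $|u(a,t)|\ge M$. As $\eta$ is arbitrary, interpolation and \eqref{eqP} show that each fixed solution of ODE type satisfies
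\begin{equation}\label{flat}
P_t\to-1,\qquad P^{|\nu|/2-1}\pa_x^\nu P\to0\quad(|\nu|\ge1)\qquad\text{uniformly as }P\to0 .
\end{equation}

\section{Key estimates for rescaled solutions}
Fix $k\ge5$. The constant $\varepsilon>0$ will be small depending only on $n,p,k$. In Appendix \ref{appA} we construct $F\in C^\infty(\R\times\R^n)$ such that
\begin{enumerate}[({f}1)]
\item $F(h,\zeta)=-q|\zeta|^2/(1+h)$ if $1+h\ge\frac12$ and $|\zeta|\le\varepsilon(1+h)$,
\item $F$ is concave and $F_h\ge0$,
\item $|DF|\le C\varepsilon$, and all higher derivatives of $F$ are bounded.
\end{enumerate}
Write $\cF(h)=F(h,\nabla h)$ and $\cF'(h)v=F_hv+F_\zeta\cdot\nabla v$. We study
\begin{equation}\label{model}
h_\tau=A_zh+h+\cF(h)+E(z,\tau),\qquad z\in\R^n,\ \tau>0 .
\end{equation}
Solutions are taken in the Duhamel sense, with polynomial growth in $z$. By (f3) they exist globally and are unique. On bounded time intervals they are differentiable with respect to the data, with a quadratic remainder.

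Put $\omega=\jz^3e^{\sigma\tau}$ with $\sigma=\frac1{8(k+4)}$. For $1\le j\le k+4$, let $Z_j$ be the space of continuous $g(z,\tau)$ with $\sup\omega^{-j}|g|<\infty$, and let $Y_j=\{g;\ g,\nabla g\in Z_j\}$. All these functions grow at most like $e^{\tau/8}$. Let $\Lambda$ be the Banach space of pairs $\lambda=(h_0,E)$ with $h_0\in C^1$, $\|h_0\|_3<\infty$ and $E\in Z_1$.

\begin{pro}\label{LP}
For every $\lambda\in\Lambda$ the following holds.
\begin{enumerate}[\rm(i)]
\item There is a unique $(\alpha,\beta)\in\R\times\R^n$ such that the solution $H$ of \eqref{model} with $H(0)=h_0-\alpha-\beta\cdot z$ belongs to $Y_1$.
\item Let $U[v_0]$ be the solution of $v_\tau=A_zv+v+\cF'(H)v$ with $v(0)=v_0$. There is a unique $\mu\in\R^n$ such that $\gamma_i=e^{-\tau/2}U[z_i-\mu_i]\in Y_1$ for $i=1,\dots,n$.
\end{enumerate}
The maps $\lambda\mapsto\alpha,\beta,\mu$ and $\lambda\mapsto H,\gamma\in Y_{k+4}$ are $C^{k+2}$, and $\lambda\mapsto H\in Y_1$ is Lipschitz. At $\lambda=0$ we have $\alpha=0$, $\beta=\mu=0$ and $D\alpha(0)(h_0,0)=\Pi_0h_0$.
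\end{pro}
\begin{proof}
By Lemma \ref{semi}, the operators
\[
\cK_ig(\tau)=\int_0^\tau e^{(\tau-s)A_i}(1-\Pi_i)g(s)\,ds-\int_\tau^\infty e^{(\tau-s)A_i}\Pi_ig(s)\,ds\qquad(i=0,1)
\]
are bounded from $Z_j$ to $Y_j$. Elements of $Y_1$ grow more slowly than $e^{\tau/2}$. Therefore (i) and (ii) are equivalent to
\begin{equation}\label{fix}
H=e^{\tau A_1}(1-\Pi_1)h_0+\cK_1(\cF(H)+E),\qquad\gamma_i=z_i+\cK_0\cF'(H)\gamma_i .
\end{equation}
For small $\varepsilon$ these are contractions in every $Y_j$. This gives existence, uniqueness and the Lipschitz bound. The operators $1-\cK_i\cF'(H)$ are invertible on every $Y_j$, uniformly in $\lambda$.

To prove smoothness, put $d=H(\lambda+\lambda')-H(\lambda)$ and $\varrho=\|\lambda'\|\omega$. We claim that for $0\le j\le k+2$
\[
d=\sum_{i=1}^jH_i(\lambda')+O(\varrho^{j+1}),
\]
together with the gradients, where $H_i:\Lambda\to Y_i$ is a bounded homogeneous polynomial of degree $i$ and all bounds are uniform in $\lambda$. The case $j=0$ is the Lipschitz bound. For $j\ge1$, Taylor's formula gives
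\[
(1-\cK_1\cF'(H))d=e^{\tau A_1}(1-\Pi_1)h_0'+\cK_1\Bigl(E'+\sum_{i=2}^j\tfrac1{i!}\cF^{(i)}(H)d^i+O(\varrho^{j+1})\Bigr).
\]
Insert the expansion of order $j-1$ in the sum, and discard the terms of degree greater than $j$ in $\lambda'$. The error is $O(\varrho^{j+1})$. This is clear where $\varrho\le1$. Where $\varrho\ge1$, both the sum and the retained terms are $O(\varrho^j)$. Inverting the operator on the left proves the claim.

The same induction applies to the equation for $\gamma$, with one more factor $\omega$. Comparing the expansions at two nearby base points shows that their coefficients, with values in $Y_{k+4}$, are continuous in $\lambda$. The converse of Taylor's theorem gives the $C^{k+2}$ regularity. The statements at $\lambda=0$ follow from $F(0)=0$ and $DF(0)=0$.
\end{proof}

\subsection{The generating function}
Define
\[
g(\lambda)=\alpha+\beta\cdot\mu .
\]
Then $g\in C^{k+2}(\Lambda)$ and $Dg(0)(h_0,0)=\Pi_0h_0$. For every affine function $l$,
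\begin{equation}\label{affine}
U[l]=l(\mu)\,U[1]+e^{\tau/2}\,\nabla l\cdot\gamma,\qquad U[1]\ge e^\tau .
\end{equation}
The inequality follows from $F_h\ge0$ and the maximum principle.

For $\xi\in\R^n$ put $\lambda_\xi=(h_0(z+\xi),E(z+e^{\tau/2}\xi,\tau))$. We call $\lambda$ \emph{regular} if $\xi\mapsto\lambda_\xi\in\Lambda$ is $C^{k+1}$. We then write $g(\xi),\alpha(\xi),\beta(\xi),\mu(\xi),H^\xi,\gamma^\xi$ for the objects attached to $\lambda_\xi$, and put $\mathsf M(\xi)=\mathrm{Id}+D\mu(\xi)$. Since $F$ does not depend on $z$,
\begin{equation}\label{shift}
H^\xi(z-e^{\tau/2}\xi,\tau)\ \text{ solves \eqref{model} with data }\ h_0-\alpha(\xi)-\beta(\xi)\cdot(z-\xi).
\end{equation}

\begin{lem}\label{contact}
If $\lambda$ is regular, then $\nabla g(\xi)=\mathsf M(\xi)^T\beta(\xi)$.
\end{lem}
\begin{proof}
It suffices to take $\xi=0$. Differentiating \eqref{shift} gives
\[
e^{\tau/2}\pa_{z_i}H-\pa_{\xi_i}H^\xi=U[l],\qquad l=\pa_i\alpha-\beta_i+\pa_i\beta\cdot z .
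\]
At $z=0$ the left side is $O(e^{5\tau/8})$. So $l(\mu)=0$ by \eqref{affine}. Therefore
\[
\pa_ig=\pa_i\alpha+\pa_i\beta\cdot\mu+\beta\cdot\pa_i\mu=\beta_i+\beta\cdot\pa_i\mu.\qedhere
\]
\end{proof}

\begin{lem}\label{sign}
If the solution $h$ of \eqref{model} with $h(0)=h_0$ is bounded from below, then $g(\lambda)\ge0$.
\end{lem}
\begin{proof}
By concavity, $\cF(h)-\cF(H)\le\cF'(H)(h-H)$. The maximum principle and \eqref{affine} give
\[
h\le H+U[\alpha+\beta\cdot z]=H+g(\lambda)U[1]+e^{\tau/2}\beta\cdot\gamma .
\]
If $g(\lambda)<0$, the right side at $z=0$ is at most $g(\lambda)e^\tau+Ce^{5\tau/8}$, which tends to $-\infty$.
\end{proof}

\section{Proof of the theorems}
Let $\varphi$ be the solution with data $\varphi_0$. Write $T=T(\varphi_0)$ and $f(u)=|u|^{p-1}u$. We shrink $\cU$ and $I\ni T$ finitely many times.

\subsection{Construction of $G$}
{\bf Step 1. Localization.}
Take $M$ from Proposition \ref{unif} with $\eta=\varepsilon^2/2$. Choose $t_0<T$ and a smooth bounded open set $\Omega_1\supset\Sigma(\varphi_0)$ with $|\varphi(\cdot,t_0)|>M$ on $\overline\Omega_1$. Then $|u|>M$ on $\overline\Omega_1\times[t_0,T(u_0))$ for $u_0\in\cU$.

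Let $\chi\in C_c^\infty(\Omega_1;[0,1])$ equal $1$ near $\Sigma(\varphi_0)$, and let $\Gamma$ be the closure of $\{0<\chi<1\}$. Choose smooth open sets $\Gamma\subset D'\Subset D$ and $\chi_1\in C_c^\infty(\Omega_1\setminus\Sigma(\varphi_0))$ with $\chi_1=1$ on $D$. By Proposition \ref{unif}, there is $M_1$ such that $|u|\le M_1$ on $\operatorname{supp}\chi_1$ for all $u_0\in\cU$.

Let $\delta>0$ be small. None of the above choices depends on it. For $S\le T(u_0)$ and $s=S-t\in(0,\delta]$, put $\tilde P=\chi P+(1-\chi)(1+s)$. By \eqref{eqP},
\begin{gather}
\tilde P_t=\Delta\tilde P-1-q\frac{|\nabla\tilde P|^2}{\tilde P}+\mathcal E,\nonumber\\
\mathcal E=q\frac{|\nabla\tilde P|^2}{\tilde P}-q\chi\frac{|\nabla P|^2}P-2\nabla\chi\cdot\nabla P-(P-1-s)\Delta\chi .\label{err}
\end{gather}
The term $\mathcal E$ vanishes outside $\Gamma$. The function $\sqrt{\tilde P}$ is uniformly Lipschitz on $\R^n$, and
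\[
\tilde P\ge s/2,\qquad\sqrt s\,|\nabla\tilde P|\le\varepsilon\tilde P .
\]
Outside $\Gamma$ this follows from \eqref{ode} or is trivial. On $\Gamma$ it holds for small $\delta$, because $\tilde P\ge c>0$ and $|\nabla\tilde P|\le C$ there. For $x\in\R^n$ and $s=\delta e^{-\tau}$, put
\begin{equation}\label{resc}
h(z,\tau)=s^{-1}\tilde P(x+\sqrt s\,z,S-s)-1,\qquad E(z,\tau)=\mathcal E(x+\sqrt s\,z,S-s).
\end{equation}
Then $(h,\nabla h)$ lies in the region of (f1), so $h$ solves \eqref{model} exactly. Define $\lambda(u_0,S,x)=(h(0),E)$.

\medskip\noindent
{\bf Step 2. Extension to $S>T(u_0)$.}
Let $f_1\in C_c^\infty(\R\setminus\{0\})$ equal $f$ on $\{M\le|u|\le M_1\}$. Let $\chi_2\in C_c^\infty(\R)$ equal $1$ on an interval containing all values of $(T(u_0)-t)|u|^{p-1}$, $u_0\in\cU$, and $0$. Let $\hat u$ solve
\[
\hat u_t=\Delta\hat u+\chi_1f_1(\hat u)+(1-\chi_1)\chi_2(s|\hat u|^{p-1})f(\hat u),\qquad\hat u|_{s=\delta}=V,
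\]
with $V=u(S-\delta)$. As a function of $(x,s)$, $\hat u$ depends only on $V$. It equals $u$ when $S\le T(u_0)$. The map $(u_0,S)\mapsto V$ is $C^1$ into $\mathcal V=X\cap C^{k+10}(\overline\Omega_1)$, since $f$ is $C^1$ and is smooth away from $0$.

The modified nonlinearity has Lipschitz constant at most $\ell/s$, for some $\ell\ge q$ independent of $\delta$. So $\hat u$ and its derivative $\dot u$ in a direction $\dot V$ satisfy
\begin{equation}\label{crude}
|\hat u|\le(\delta/s)^\ell\|V\|_\infty,\qquad|\dot u|\le(\delta/s)^\ell\|\dot V\|_\infty .
\end{equation}
In $D$ the equation is $\hat u_t=\Delta\hat u+f_1(\hat u)$. By \eqref{local} and local Schauder estimates, $\hat u,\dot u,\pa_s\hat u,\pa_s\dot u$ are bounded in $C^{k+4}(\overline{D'})$ uniformly for $s\in(0,\delta]$, when $V,\dot V$ are bounded in $\mathcal V$. Hence
\[
V\mapsto\hat u\in C([0,\delta];C^{k+4}(\overline{D'}))
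\]
is $C^1$. Indeed, it is the $C^1$ limit as $s_1\to0$ of the $C^1$ maps obtained by replacing $s$ with $\max\{s,s_1\}$.

Extend $u\mapsto|u|^{1-p}/(p-1)$ from $\{M\le|u|\le M_1\}$ to a smooth positive function on $\R$. Define $\mathcal E$ on $\Gamma$ by \eqref{err}, with this function of $\hat u$ in place of $P$, and by $0$ elsewhere. The function $h(0)$ depends only on $V$ and $x$. This defines $\lambda(u_0,S,x)$ for all $(u_0,S)\in\cU\times I$. It is regular, and
\[
\lambda(u_0,S,x+\sqrt\delta\,\xi)=\lambda(u_0,S,x)_\xi .
\]
Its $x$-derivatives up to order $k+1$ are $C^1$ in $(u_0,S)$. We put
\[
G(u_0,S,x)=g(\lambda(u_0,S,x)),\qquad x\in\R^n .
\]
This function has the regularity stated in Theorem \ref{thm2}.

\medskip\noindent
{\bf Step 3. Choice of $\delta$ and $\Omega$.}
At $(\varphi_0,T,a)$, uniformly for $a\in\Sigma(\varphi_0)$, we have in $\Lambda$
\begin{equation}\label{small}
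\pa_\xi^\nu\lambda_\xi|_{\xi=0}\to0\quad(|\nu|\le k+1),\qquad\delta\,\pa_S\lambda\to(-1,0)\qquad\text{as }\delta\to0 .
\end{equation}
Indeed, by \eqref{ode} every $z$-derivative of $h(0)$ is bounded by $C\jz^2$, and by \eqref{flat} it tends to $0$ locally uniformly. The $\xi$-derivatives of $E$ are bounded and vanish for $|z|\le c/\sqrt\delta$. Since the weight is $\jz^3$, the first limit follows. We may compute $\pa_S\lambda$ from the side $S\le T$, where $\hat u=\varphi$. Then $\pa_SE$ is bounded independently of $\delta$. Also $\delta\pa_Sh(0)=\chi P_t$ is bounded in $C^2$ as a function of $z$, and tends to $-1$ locally. This gives the second limit.

By \eqref{small}, $\mathsf M\to\mathrm{Id}$ and $\delta\pa_SG\to-1$ on $\Sigma(\varphi_0)$. We fix a small $\delta$; one more smallness condition appears in the proof of (iii). By compactness we can choose $\Omega\supset\Sigma(\varphi_0)$, $\cU$ and $I$ such that $\chi=1$ near $\overline\Omega$, and such that $\mathsf M$ is invertible and $\pa_SG<0$ on $\cU\times I\times\overline\Omega$. By Proposition \ref{unif} we may assume that $T(u_0)\in I$ and $\Sigma(u_0)\subset\Omega$ for $u_0\in\cU$.

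\subsection{Proof of Theorem \ref{thm2}}
(i) Let $S=T(u_0)$. The function $h$ in \eqref{resc} satisfies $h\ge-\frac12$. So $G_{u_0}\ge0$ on all of $\R^n$ by Lemma \ref{sign}.

If $x\in\Sigma(u_0)$, then $\tilde P(x,t)\le Cs$. Since $\sqrt{\tilde P}$ is Lipschitz, $|h|+|\nabla h|\le C\jz^2$. Thus $h\in Y_1$. By uniqueness in Proposition \ref{LP}, $\alpha=0$ and $\beta=0$, so $G_{u_0}(x)=0$.

Conversely, a zero $x\in\overline\Omega$ of $G_{u_0}$ is a critical point. Lemma \ref{contact} gives $\beta=0$, and then $\alpha=g=0$. So $h=H\in Y_1$, and $P(x,t)=s(1+h(0,\tau))\to0$. Hence $x\in\Sigma(u_0)$.

\medskip\noindent
(ii) At $x=a\in\Sigma(u_0)$ we have $G_{u_0}(a+\sqrt\delta\,\xi)=g(\xi)$. On compact sets and for large $\tau$, $|w_a|=\kappa(1+h)^{-\frac1{p-1}}$ up to a shift of $\tau$. Moreover $|h(\tau)|_3\to0$, because $u_0\in\cO$ and $|h|\le C\jz^2$. The assertion now follows from Proposition \ref{profile} and $q(p-1)=p$.

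\medskip\noindent
(iii) The functionals $\psi\mapsto\Pi_0\pa^\nu\psi$ are linearly independent on $C_c^\infty(\R^n)$. Choose $\psi_\nu\in C_c^\infty(\R^n)$ with $\Pi_0\pa^{\nu'}\psi_\nu=\delta_{\nu\nu'}$ for $|\nu|,|\nu'|\le k$. We regard $G$ as a function of $V\in\mathcal V$, and differentiate at $V=\varphi(T-\delta)$ in the direction
\[
\dot V_{i,\nu}=-\delta f(V)\,\psi_\nu\bigl((x-a_i)/\sqrt\delta\bigr)\in C_c^\infty(\Omega_1).
\]
At the center $a_j$, the variation of $h(0)$ is $\psi_\nu(z+(a_j-a_i)/\sqrt\delta)$. For $j\ne i$ all its derivatives tend to $0$ in $\|\cdot\|_3$ as $\delta\to0$.

Since $|\dot V_{i,\nu}|\le C\delta^{1-q}$, \eqref{crude} gives $|\dot u|\le C\delta s^{-\ell}$. In $D$ the function $\dot u$ vanishes at $t=T-\delta$. Extended by $0$, it solves $\dot u_t=\Delta\dot u+f'(\varphi)\dot u$ in the fixed cylinder $D\times[t_0,T)$. By \eqref{local} and interior estimates, the variation of $\mathcal E$ and its $x$-derivatives are $O(\delta)$.

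By \eqref{small} and $Dg(0)(h_0,0)=\Pi_0h_0$, the variation of $\delta^{|\nu'|/2}\pa_x^{\nu'}G(a_j)$ therefore tends to $\delta_{ij}\delta_{\nu\nu'}$. So for small $\delta$ the directions $\dot V_{i,\nu}$ generate all variations of the jets.

It remains to approximate these directions by variations of $u_0$. Let $\mathcal S(t,t')$ be the evolution operator of $v_t=\Delta v+f'(\varphi)v$ on $X$, and let $t_1=T-\delta$. For $t<T$ the range of $\mathcal S(t,0)$ is dense in $X$. Indeed, a finite measure annihilating it generates an $L^2$ solution of the adjoint equation on $[0,t)$ that vanishes at time $0$. For the heat equation with a bounded potential, backward uniqueness holds in $L^2$ \cite{LM}. So the measure is zero.

For $t<t_1$, the operator $\mathcal S(t_1,t):X\to\mathcal V$ is bounded. Hence the closure of $\mathcal S(t_1,0)X$ in $\mathcal V$ contains $\mathcal S(t_1,t)\dot V_{i,\nu}$. These functions tend to $\dot V_{i,\nu}$ in $\mathcal V$ as $t\to t_1$. So the derivative in (iii) has dense range in a finite dimensional space, and is onto.\qed

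\subsection{Proof of Theorems \ref{thm1} and \ref{thm3}}
Fix a finite list $(L_i,m_i)_{1\le i\le N}$, where $m_i\ge4$ is even and $m_i=4$ if $L_i\ge1$. Let $c_i$ be the corresponding value of $\cod$, and let $k>\max m_i$. For $x_i\in\Omega$ and $L_i$-dimensional subspaces $W_i$, let $\Xi(u_0,S,(x_i,W_i)_i)$ consist of the quantities
\[
G,\qquad\nabla G,\qquad D^2G|_{W_i^\perp\times W_i},\qquad D^jG|_{W_i^\perp}\quad(2\le j\le m_i-1),
\]
evaluated at $(u_0,S,x_i)$ and written in local frames on the Grassmannians. This is a $C^1$ map with $\sum_i(1+n+L_i(n-L_i)+c_i)$ components. The variables $(S,x_i,W_i)$ range in a manifold of dimension $1+\sum_i(n+L_i(n-L_i))$. The difference of these numbers is
\[
\mathsf d=\sum_i(1+c_i)-1 .
\]
Suppose that $x_i\in\Sigma(u_0)$, $W(x_i)=W_i$ and $m(x_i)\ge m_i$ for all $i$. Then $\Xi=0$ at $S=T(u_0)$, by Theorem \ref{thm2} (i) and (ii). Here we use that, at a minimum, the cubic term vanishes on the kernel of the Hessian. By (iii), $D_{u_0}\Xi$ is onto at $u_0=\varphi_0$, $S=T$, $x_i=a_i$.

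\begin{proof}[Proof of Theorem {\rm\ref{thm1}}]
If \eqref{count} fails for $u_0\in\cO$, then $u_0$ realizes in the above sense, at distinct points, a list with $\mathsf d>d$. There are countably many lists. Fix one, and let $\mathcal B$ be the set of all $(v,y,S,x_i,W_i)$ realizing it with $u_0=\Upsilon(y)+v\in\cO$ and $S=T(u_0)$.

Apply Theorem \ref{thm2} at a point of $\mathcal B$. We get a closed product neighborhood, with compact finite dimensional factor, in which $\mathcal B\subset\{\Xi=0\}$. We may assume that near it $D_v\Xi$ is onto on a fixed finite dimensional subspace $X_0\subset X$. The projection to $X$ of the zeros of $\Xi$ in this neighborhood is closed. The zeros with $v$ in a given coset of $X_0$ lie in a $C^1$ manifold of dimension $\dim X_0+d-\mathsf d<\dim X_0$. So they project to a null subset of the coset, and the projection is nowhere dense.

Since $X$ is separable, countably many such neighborhoods cover $\mathcal B$. Hence the set of exceptional $v$ is meager.
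\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm3}}]
Use the list of $\varphi_0$. We show that the derivative of $\Xi$ in $(S,x_i,W_i)$ is injective at the base point. Take a vector in its kernel and omit the index $i$. The first two components give $\dot S=0$ and $\dot x\in W^\perp$.

If $L=0$, the last component gives $\dot x\cdot\nabla Q\equiv0$ for the leading form $Q$. So $Q(\dot x)=0$, and $\dot x=0$.

If $L\ge1$, represent the variation of $W^\perp$ by a linear map $R:W^\perp\to W$, and put $y=R\dot x$. The remaining components give
\[
D^3G(\dot x,\dot x,y)+D^2G(y,y)=0,\qquad D^4G(\dot x,\dot x,\dot x,\dot x)+3D^3G(\dot x,\dot x,y)=0 .
\]
It follows that $G_{\varphi_0}(a+t\dot x+\frac{t^2}2y)=o(t^4)$. Definiteness gives $\dot x=0$, and the third component then gives $R=0$.

By the implicit function theorem, $\{\Xi=0\}$ projects, near the base point, diffeomorphically onto a $C^1$ submanifold of $X$ of codimension $\mathsf d$. The data described in the theorem lie on it, because the range of a Hessian of fixed rank varies continuously.

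Conversely, take a zero of $\Xi$ near the base point and expand $G(u_0,S,\cdot)$ at $x_i$. Give weight $1$ to $W_i^\perp$ and weight $2$ to $W_i$. All terms of weight less than $m_i$ vanish. The part of weight $m_i$ is close to that of $G_{\varphi_0}$ at $a_i$, so it is positive definite. Hence $G(u_0,S,\cdot)>0$ in a punctured ball of fixed radius about $x_i$. It is positive in the rest of $\overline\Omega$ by continuity. Since $\pa_SG<0$, Theorem \ref{thm2} gives $S=T(u_0)$ and $\Sigma(u_0)=\{x_1,\dots,x_N\}$, with the prescribed $L_i$ and $m_i$.
\end{proof}

\appendix
\section{Construction of the nonlinear term}\label{appA}
Take a smooth convex function $\psi$ on $[0,\infty)$ with $\psi(r)=qr^2$ for $r\le1$ and $\psi(r)=c_1r-c_2$ for $r\ge2$. Then $c_1,c_2>0$. Put
\[
\mathcal N(\varrho,\zeta)=\sup_{0\le r\le2}\bigl\{\varepsilon\psi'(r)|\zeta|-\varepsilon^2(r\psi'(r)-\psi(r))\varrho\bigr\}.
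\]
This function is convex, homogeneous of degree one, nonincreasing in $\varrho$ and $C\varepsilon$-Lipschitz. It equals $\varepsilon^2\varrho\,\psi(|\zeta|/(\varepsilon\varrho))$ for $\varrho>0$, and $c_1\varepsilon|\zeta|-c_2\varepsilon^2\varrho$ for $|\zeta|\ge2\varepsilon\varrho$. So it is smooth outside the half line $\{\zeta=0,\varrho\le0\}$, and its derivatives are bounded at positive distance from this half line.

The affine function $l=c_2\varepsilon^2(\frac14-\varrho)$ satisfies $l-\mathcal N=c_2\varepsilon^2/4$ on the half line, and $\mathcal N-l\ge c_2\varepsilon^2/4$ for $\varrho\ge\frac12$. Let $\vartheta$ be smooth and convex, with $\vartheta(y)=|y|$ for $|y|\ge c_2\varepsilon^2/8$. The regularized maximum $\frac12(x+y+\vartheta(x-y))$ is convex and nondecreasing in $x$ and $y$. Hence
\[
F(h,\zeta)=-\tfrac12\bigl(\mathcal N+l+\vartheta(\mathcal N-l)\bigr)\big|_{\varrho=1+h}
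\]
satisfies (f1)--(f3).

\section{Asymptotics of rescaled solutions}
\begin{pro}\label{profile}
Let $\lambda$ be regular, with $\alpha=0$, $\beta=0$ and $\mathsf M=\mathsf M(0)$ invertible. Assume that $h=H$ is smooth in $z$, that $(h,\nabla h)$ lies in the region of {\rm(f1)}, and that $|h(\tau)|_3\to0$. Assume that $E$ is bounded and vanishes for $|z|\le ce^{\tau/2}$. Let $W$ be the range of $\nabla^2g(0)$. Then, locally uniformly in $z$:
\begin{enumerate}[\rm(i)]
\item If $W\ne\{0\}$, then $h=\frac1{4q\tau}(|z_W|^2-2\dim W)+O(\tau^{-2}\log\tau)$.
\item If $g(\xi)=Q(\xi)+o(|\xi|^m)$ with $Q$ homogeneous of degree $m\in[3,k]$, then $e^{(m/2-1)\tau}h\to c_0e^{-\Delta}Q$ for some $c_0>0$.
\end{enumerate}
\end{pro}
\begin{proof}
{\bf Step 1.}
Suppose that $g(\xi)=O(|\xi|^m)$ with $2\le m\le k$. This always holds for $m=2$. By Lemma \ref{contact}, $\beta(\xi)=O(|\xi|^{m-1})$. Hence
\[
\alpha(\xi)+\beta(\xi)\cdot(z-\xi)=\beta(\xi)\cdot(z-\mu(0))+O(|\xi|^m).
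\]
For fixed $(z,\tau)$, \eqref{shift} therefore gives
\[
H^\xi(z,\tau)=h(z+e^{\tau/2}\xi,\tau)-e^{\tau/2}\beta(\xi)\cdot\gamma(z,\tau)+O(|\xi|^m).
\]
Comparing Taylor coefficients, we get
\begin{equation}\label{taylor}
e^{|\nu|\tau/2}\pa_z^\nu h-e^{\tau/2}\pa^\nu\beta(0)\cdot\gamma=\pa_\xi^\nu H^\xi|_{\xi=0}\in Y_{k+4}\qquad(|\nu|\le m-1).
\end{equation}
For $|\nu|=1$ the right side is in $Y_1$. So $\gamma_v=(D\beta(0)v)\cdot\gamma$ satisfies
\begin{equation}\label{grad}
\|v\cdot\nabla h-\gamma_v\|_3\le Ce^{-3\tau/8}|v|\qquad(v\in\R^n).
\end{equation}
Since $\nabla^2g(0)=\mathsf M^TD\beta(0)$, the kernel of $D\beta(0)$ is $W^\perp$. By (f1),
\begin{equation}\label{quad}
|\cF(h)|\le C|\nabla h|^2,\qquad|\cF'(h)\phi|\le C|\nabla h|(|\phi|+|\nabla\phi|).
\end{equation}
All Gaussian moments of $E$ decay faster than any exponential.

\medskip\noindent
{\bf Step 2. Proof of (i).}
Put $y_v=\Pi_0\nabla\gamma_v$ and $R=\cF'(h)\gamma_v$. By \eqref{fix} and Lemma \ref{semi}, for $j=3,6$,
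\begin{equation}\label{duh}
\begin{gathered}
y_v'=\tfrac12\Pi_0(zR),\\
\|\gamma_v(\tau)-y_v(\tau)\cdot z\|_j\le C\int_0^\infty e^{-\frac{|\tau-s|}2}(1+|\tau-s|^{-\frac12})|R(s)|_j\,ds .
\end{gathered}
\end{equation}
The number $\mathsf n=\sup_se^{-|\tau-s|/8}\|\gamma_v(s)\|_3$ is finite. Since $|R|_3\le C\varepsilon\|\gamma_v\|_3$, \eqref{duh} gives $\mathsf n\le C|y_v(\tau)|+C\varepsilon\mathsf n$. For small $\varepsilon$ we get
\begin{equation}\label{cone}
\|\gamma_v(s)\|_3\le Ce^{|\tau-s|/8}|y_v(\tau)|\qquad(s,\tau\ge0).
\end{equation}
With $s=0$ this shows that $|y_v(\tau)|\ge ce^{-\tau/8}|v|$ for $v\in W$.

Define $b(\tau):W\to W$ by $bv=(y_v)_W$, and extend it by $0$ on $W^\perp$. The matrix $\Pi_0\nabla^2h$ is symmetric, and $\gamma_v=0$ for $v\in W^\perp$. So \eqref{grad} gives
\[
\Pi_0\nabla^2h=b+O(e^{-3\tau/8}),\qquad y_v=bv+O(e^{-3\tau/8}|v|).
\]
Thus $b\to0$. For large $\tau$ we have $|bv|\ge\frac12|y_v|$ on $W$, and $|b|\ge ce^{-\tau/8}$. By \eqref{grad} and \eqref{cone}, $|\nabla h(s)|_3\le Ce^{|\tau-s|/8}|b(\tau)|$. Hence, by \eqref{quad} and \eqref{duh},
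\begin{equation}\label{rem}
\begin{gathered}
\Pi_0h=-\int_\tau^\infty e^{\tau-s}\Pi_0(\cF(h)+E)\,ds=O(|b|^2),\\
|h|_4\le C|b|,\qquad\|\gamma_v-y_v\cdot z\|_6\le C|b||y_v| .
\end{gathered}
\end{equation}
So $R=-2q\nabla h\cdot y_v+O(|b|^2|y_v|\jz^{10})$. The first equation in \eqref{duh} becomes
\[
b'=-2qb^2+\mathsf Rb\quad\text{on }W,\qquad|\mathsf R|\le C|b|^2 .
\]
As $b$ is symmetric up to $o(|b|)$, we get $(\operatorname{tr}b)'\le-c|b|^2$. Thus $\int^\infty|b|^2d\tau<\infty$. On $W$,
\[
(b^{-1})'=2q\,\mathrm{Id}-b^{-1}\mathsf R .
\]
Gronwall's inequality gives $|b^{-1}|\le C\tau$, and then $b^{-1}=2q\tau\,\mathrm{Id}+o(\tau)$. So $|b|\le C/\tau$, which improves the error to $O(\log\tau)$. Finally, \eqref{grad} and \eqref{rem} give $\nabla h=bz+O(\tau^{-2}\jz^6)$ and $\Pi_0h=O(\tau^{-2})$. This proves (i).

\medskip\noindent
{\bf Step 3. Proof of (ii).}
Now $D\beta(0)=0$, so $|\nabla h|_3\le Ce^{-3\tau/8}$. In this step all bounds and limits hold with some polynomial weight in $z$.

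The function $\tilde U=e^{-\tau}U[1]\ge1$ solves $\tilde U_\tau=A_z\tilde U+\cF'(h)\tilde U$. For small $\varepsilon$, Gronwall's inequality gives $\|\tilde U\|_3\le Ce^{\tau/8}$. By \eqref{quad}, $\cF'(h)\tilde U$ and $\cF'(h)\gamma$ are $O(e^{-\tau/4})$. Hence $\tilde U$ tends to a constant $c_0\ge1$, and $\Pi_0\gamma\to0$.

The function in \eqref{shift} is $h+O(|\xi|^2)$, and $\gamma^\xi(z-e^{\tau/2}\xi,\tau)$ has data $z-\mu(0)-\mathsf M\xi+O(|\xi|^2)$. Differentiating at $\xi=0$, we get
\[
D_\xi\gamma^\xi-e^{\tau/2}D_z\gamma=-e^{\tau/2}\tilde U\,\mathsf M .
\]
The first term is $O(e^{\tau/8})$. So $D_z\gamma\to c_0\mathsf M$, and $\gamma\to c_0\mathsf Mz$. Put $\theta=\frac m2-1$. By \eqref{taylor} and Lemma \ref{contact},
\begin{equation}\label{top}
e^{\theta\tau}\pa^\nu h\to c_0\,\pa^\nu\beta(0)\cdot\mathsf Mz=c_0\,\pa^\nu Q(z)\qquad(|\nu|=m-1).
\end{equation}

For $|\nu|\le m-2$ put $b_\nu=\Pi_0\pa^\nu h$. By \eqref{taylor}, $b_\nu=O(e^{(1/8-|\nu|/2)\tau})$. Moreover
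\[
b_\nu'=(1-\tfrac{|\nu|}2)b_\nu+\Pi_0\pa^\nu(\cF(h)+E).
\]
If $\nabla h=O(e^{-\theta'\tau})$, then $b_\nu=O(e^{-2\theta'\tau})$. This is already known when $2\theta'\le\frac{|\nu|}2-\frac18$. Otherwise it follows from \eqref{quad} by integrating the equation from $\infty$.

By Taylor's formula, $h$ and $\nabla h$ are controlled by the $b_\nu$ and the derivatives of order $m-1$. So $\theta'$ improves to $\min\{2\theta',\theta\}$. Starting from $\theta'=\frac38$, we reach $b_\nu=O(e^{-2\theta\tau})$ in finitely many steps. Together with \eqref{top}, this proves (ii).
\end{proof}

\section{Continuity of the blowup time and uniform ODE behavior}\label{appC}
We prove Proposition \ref{unif}. Let $T=T(\varphi_0)$, and take $M_0\ge\frac2{p-1}$ with $\|\varphi(t)\|_\infty^{p-1}\le M_0/(T-t)$. Call $t_1\le T(u_0)$ \emph{admissible} if
\begin{equation}\label{adm}
\|u(t)\|_\infty^{p-1}\le4M_0/(t_1-t)\qquad\text{for }0\le t<t_1 .
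\end{equation}

\noindent{\bf Step 1. Local inequalities.}
Let $t_1$ be admissible. For $a\in\R^n$ and $\delta_a\le t_1/2$, consider the rescaled solution $\delta_a^{1/(p-1)}u(a+\sqrt{\delta_a}\,x,t_1+\delta_at)$ for $t\in[-1,0)$. We still call it $u$. Let $v\ge1$ solve
\begin{equation}\label{lin}
v_t=\Delta v+p|u|^{p-1}v\quad\text{in }\R^n\times(-1,0),\qquad v(\cdot,-1)=1 .
\end{equation}
By \eqref{adm} and parabolic estimates, $v,u,\nabla u,\nabla^2u,u_t$ are bounded by fixed multiples of negative powers of $s=-t$. So there is $\ell=\ell(n,p,M_0)$ for which the growth assumptions of Lemma \ref{bar} hold in all applications below, provided $K\ge\ell$. Fix a small $\eta'\le\kappa^p/12$, and then $K\ge\max\{\ell,K_0(\ell,\eta')\}$.

Let $a\in\Sigma(\varphi_0)$, say with $w_a\to\kappa$. Choose $\delta_a$ small, and then $(u_0,t_1)$ close to $(\varphi_0,T)$. Then $u(\cdot,-1)$ is as close to $\kappa$ in $C^2(\overline{B_{9K}})$ as we wish. We compare $u_t$ with $|u|^p$, in the spirit of Friedman-McLeod \cite{FM}. The functions
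\[
\tfrac34\kappa^pv-u_t,\qquad|u|^p-\tfrac54\kappa^pv
\]
are subsolutions of the equation in \eqref{lin}, and are negative on $\overline{B_{9K}}$ at $t=-1$. By Lemma \ref{bar} (i), in $B_{3K}\times[-1,0)$ we have
\[
u_t\ge\tfrac23\kappa^pv\ge\tfrac12|u|^p,\qquad\text{and hence}\quad u\ge\tfrac\kappa2 .
\]
The term $|\nabla P|^2/P$ is convex in $(P,\nabla P)$. So for a unit vector $y$, $\pa_y^2P$ is a subsolution of the linearization of \eqref{eqP}. Equivalently, $u^p\pa_y^2P$ is a subsolution of the equation in \eqref{lin}. Applying Lemma \ref{bar} (i) to $u^p\pa_y^2P-\eta'v$ gives $u^p\pa_y^2P\le2\eta'v$ in $B_K\times[-1,0)$. In this cylinder we have obtained the scale invariant inequalities
\begin{equation}\label{two}
P_t\le-\tfrac12,\qquad\nabla^2P\le3\kappa^{-p}\eta'|P_t|\,\mathrm{Id}.
\end{equation}

If $a\notin\Sigma(\varphi_0)$, Lemma \ref{bar} (ii) applies for small $\delta_a$ and bounds $u$ near $a$. It also applies to all large $|a|$ with one common $\delta_a$, because $\varphi(t)\in X$. Taking $u=\varphi$ and $t_1=T$, we see that $\Sigma(\varphi_0)$ is compact and nonempty.

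We return to the original variables. A finite covering gives $M_1$ with the following property. If $(u_0,t_1)$ is close to $(\varphi_0,T)$ and $t_1$ is admissible, then at all points with $t<t_1$ and $|u|\ge M_1$ we have $x\in\Omega_0$, $t\ge T/2$ and \eqref{two}. At such points $P\ge\frac12(t_1-t)$, so $|u|^{p-1}\le M_0/(t_1-t)$.

\medskip\noindent
{\bf Step 2. The blowup time.}
Choose $t_2<T$ with $2(T-t_2)M_1^{p-1}\le M_0$, and a small $\eta''<\min\{\eta,(T-t_2)/10\}$. Shrink $\cU$ so that $\|u(t)\|_\infty^{p-1}\le2M_0/(T-t)$ on $[0,T-\eta'']$. Then $T-\eta''$ is admissible.

If $t_1$ is admissible and $|t_1-T|\le\eta''$, then \eqref{adm} holds with $3M_0$ in place of $4M_0$. For $t\le t_2$ this follows from the last bound, and for $t\ge t_2$ from Step 1. So if $t_1<T(u_0)$, slightly larger times are admissible too. It follows that $\min\{T(u_0),T+\eta''\}$ is admissible.

If $T(u_0)>T+\eta''$, then $\|u(t)\|_\infty^{p-1}\le4M_0/\eta''$ on $[0,T]$. Since $\varphi$ is unbounded, this is impossible for $u_0$ close to $\varphi_0$. Hence $|T(u_0)-T|\le\eta''$, and $T(u_0)$ is admissible. This proves (a1) for $u$, and \eqref{two} wherever $|u|\ge M_1$.

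\medskip\noindent
{\bf Step 3. The gradient.}
Let $M\ge M_1$ be so large that $P\le T/4$ where $|u|\ge M$. Fix $t$. Suppose that the compact set $\{|u|\ge M,\ |\nabla P|^2\ge\eta P\}$ is nonempty, and let $P$ attain its minimum $P_0$ over this set at $x_0$. Then $\min\{\sqrt P,\sqrt{P_0}\}$ is $\frac12$-Lipschitz.

Let $P(x,t)=r^2\le P_0$. Then $|u|\le Cr^{-2/(p-1)}$ in $B_r(x)$ at time $t$. The same holds at earlier times, because $|u|$ increases above the level $M_1$. Interior estimates give $|P_t(x,t)|\le C(n,p)$. By \eqref{two}, $\nabla^2P\le C_1\eta'\,\mathrm{Id}$ on $\{P\le P_0\}$, with $C_1=C_1(n,p)$.

Follow the ray from $x_0$ in the direction $-\nabla P(x_0)$ for the length $|\nabla P(x_0)|/(C_1\eta')$. By Taylor's formula it stays in $\{P\le P_0\}$, and at its end
\[
0<P\le P_0-\frac{|\nabla P(x_0)|^2}{2C_1\eta'} .
\]
This is a contradiction if $\eta'$ was chosen with $2C_1\eta'\le\eta$. So $|\nabla P|^2\le\eta P$ wherever $|u|\ge M$.

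The bound $|u|\le Cr^{-2/(p-1)}$ in $B_r(x)\times(t-r^2,t]$ now holds at all these points. In a smaller cylinder of comparable size, $|u|$ is then comparable to $|u(x,t)|$. Interior estimates give the last part of \eqref{ode}.

\medskip\noindent
{\bf Step 4. Condition (a2).}
Let $a\in\Sigma(u_0)$. By (a1) and the energy argument of \cite{GK85}, which is valid for all $p>1$, every sequence $\tau_j\to\infty$ has a subsequence along which $w_a(z,\tau_j+\tau)$ converges locally to a bounded stationary solution $w(z)$. By \eqref{ode}, after a change of sign, $w>0$, the function $w^{1-p}$ and its derivatives grow at most polynomially, and
\[
\mathsf h:=\tfrac w{p-1}+\tfrac z2\cdot\nabla w\ge\tfrac12w^p .
\]
Such a profile is constant (compare \cite{WWW0}). Indeed, $\mathcal L=A_z-\frac1{p-1}+pw^{p-1}$ is symmetric in $L^2_\rho$, and
\[
\mathcal L\mathsf h=\mathsf h,\qquad\mathcal Lw^p=w^p+p(p-1)w^{p-2}|\nabla w|^2 .
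\]
So $\int\mathsf h\,w^{p-2}|\nabla w|^2\rho\,dz=0$, and $w=\kappa$. Thus $u_0\in\cO$.\qed

\end{document}
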